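\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{Exceptions to the mixed Littlewood conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the mixed Littlewood conjecture of de Mathan and Teuli\'e, by constructing a real number $\alpha$ and an increasing sequence $n_0\mid n_1\mid n_2\mid\cdots$ for which the multiples $n_k\alpha$ are uniformly badly approximable. We also prove that the set of $\alpha$ for which the conjecture fails for at least one sequence has Hausdorff dimension zero. The $p$-adic case of the conjecture remains open.
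\end{abstract}
\maketitle

\section{Introduction}
Write $\|\cdot\|$ for the distance to the nearest integer, and for $\alpha\in\R$ put $c(\alpha)=\liminf_{q\to\infty}q\|q\alpha\|$. The number $\alpha$ is \emph{badly approximable} if $c(\alpha)>0$, that is, if it is irrational with bounded partial quotients. By a \emph{chain} we mean a sequence $\CD=(n_k)_{k\ge0}$ of integers with $1=n_0<n_1<\cdots$ and $n_k\mid n_{k+1}$. A chain defines the pseudo-absolute value $|q|_{\CD}=\min\{1/n_k : n_k\mid q\}$, which is the $p$-adic absolute value when $n_k=p^k$.

The mixed Littlewood conjecture, proposed by de Mathan and Teuli\'e~\cite{dMT} in 2004, asserts that the following question has a positive answer. See~\cite{BBEK,HH} for this formulation.\\

\textbf{Question: } Is it true that, for every $\alpha\in\R$ and every chain $\CD$,
\begin{equation}\label{eqn:MLC}
\inf_{q\ge1}\ q\,|q|_{\CD}\,\|q\alpha\|=0\,?
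\end{equation}

Since the left side of~\eqref{eqn:MLC} is at most $c(n_k\alpha)$ for each $k$, it vanishes for all chains as soon as
\begin{equation}\label{eqn:lagrange}
c(n\alpha)\to0\quad\textrm{as } n\to\infty.
\end{equation}
Einsiedler, Fishman and Shapira~\cite{EFS} proved that $\inf_n c(n\alpha)=0$ for every $\alpha$. Badziahin, Bugeaud, Einsiedler and Kleinbock~\cite[Problem 3.2]{BBEK} asked whether~\eqref{eqn:lagrange} always holds.

Our first theorem answers both questions in the negative.

\begin{theorem}\label{thm:counter}
There exist $\alpha\in\R$, $\delta>0$ and a chain $\CD=(n_k)$ such that $q\|qn_k\alpha\|\ge\delta$ for all $q\ge1$ and $k\ge0$. Consequently $q\,|q|_{\CD}\|q\alpha\|\ge\delta$ for all $q\ge1$.
\end{theorem}

Our second theorem shows that every such example has zero entropy. For badly approximable $\alpha$, let $p(\ell,\alpha)$ be the number of distinct blocks of length $\ell$ in its sequence of partial quotients, and let $h(\alpha)=\lim_{\ell\to\infty}\frac1\ell\log p(\ell,\alpha)$.

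\begin{theorem}\label{thm:entropy}
Suppose $\alpha$ is badly approximable and $h(\alpha)>0$. Then $c(n\alpha)\to0$ as $n\to\infty$, and hence~\eqref{eqn:MLC} holds for every chain $\CD$.
\end{theorem}

Together the two theorems give the size of the exceptional set.

\begin{corollary}\label{cor:dimension}
The set of $\alpha\in\R$ for which~\eqref{eqn:MLC} fails for some chain is nonempty, and its Hausdorff and packing dimensions are zero. The same is true of the set of $\alpha$ for which~\eqref{eqn:lagrange} fails.
\end{corollary}

Earlier constructions over $\R$ required an unbounded extra factor in~\eqref{eqn:MLC}. For instance, Badziahin and Velani~\cite{BV} obtained a positive infimum for a doubly exponential chain after inserting $\log\log q\cdot\log\log\log q$. Counterexamples were known for the function field analogue; see~\cite{ANL,LS}. The ratios $n_{k+1}/n_k$ in our construction are perfect squares for which we have no uniform bound. Thus we do not decide~\eqref{eqn:MLC} for chains with bounded ratios, and in particular not for $n_k=p^k$.

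In the positive direction, Einsiedler and Kleinbock~\cite{EK} proved that the exceptions have dimension zero when $n_k=b^k$. In~\cite{BBEK} it is shown that~\eqref{eqn:MLC} holds for $n_k=p^k$ when $h(\alpha)>0$, and that~\eqref{eqn:lagrange} holds when a tail of the continued fraction of $\alpha$ is recurrent. The closest work to Theorem~\ref{thm:entropy} is that of Aka and Gonen Cohen~\cite{AGC}, who prove equidistribution of Hecke neighbours at a fixed prime under a positive entropy assumption and apply it to patterns in continued fractions. In Theorem~\ref{thm:entropy} the multiplier runs over all integers and there is no averaging. Both features are needed to treat arbitrary chains.

Sections~\ref{sec:counter} and~\ref{sec:entropy} are independent of each other and contain the proofs of the two theorems. The corollary is deduced in Section~\ref{sec:cor}.

The proof of Theorem~\ref{thm:entropy} adapts Schmieding's argument~\cite{Sch} for invariant random compacts of $\times p,\times q$, which builds on work of Kra and Schmieding~\cite{KS}. That argument obtains a measure of positive entropy from a variational principle and disintegrates it into an equivariant family of measures on the circle. It then shows that almost every member of the family is Haar measure, by studying the difference of two points drawn independently from the same member. In our setting the family comes from a limit of Hecke correspondences, and its members are measures on the space of lattices. The difference of two lattices $y,y'$ is a matrix $g$ with $y'=gy$. No second commuting map is available, so we analyze this difference directly. We first show that it is rarely very small, and then shear it to obtain invariance under unipotent subgroups.

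The proof of Theorem~\ref{thm:counter} is algebraic. Continued fractions with bounded digits can be written as words with bounded exponents in finitely many parabolic matrices. An explicit identity places two affine copies of a system with four parabolics inside a system with thirteen, and one copy is an integer multiple of the other modulo $1$. To iterate this, we show that the system with four parabolics contains an affine copy of a system with any prescribed finite set of rational fixed points. The bound on the exponents does not grow under these operations.

\subsection{Acknowledgments}
Besides~\cite{Sch}, we borrow from several sources. The shearing in Proposition~\ref{prop:drift} is Ratner's~\cite{Ratner}, in the form developed by Lindenstrauss~\cite{Lin}, including his use of the diagonal flow to reach a good scale. The plan of proving non-atomicity first and invariance second is also that of Benoist and Quint~\cite{BQ}. Conjugating a parabolic by a word is a form of the folding lemma for continued fractions (see~\cite{vdPS}), and the descent in Proposition~\ref{prop:available} is modelled on Belyi's~\cite{Belyi}.

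\section{Notation and background}
The set of Borel probability measures on a space $Z$ is denoted $\CM(Z)$, and $g\nu$ is the image of a measure $\nu$ under a map $g$. For a vector, matrix or polynomial, $|\cdot|_\infty$ is the largest modulus of an entry or coefficient.

\subsection{Continued fractions}
We allow negative digits in continued fractions $[d_0;d_1,\ldots,d_L]$. The usual estimates survive when the digits are not too small.

\begin{lemma}\label{lemma:cf}
Let $\beta=[d_0;d_1,\ldots,d_L]$, where the $d_i$ are integers and $3\le|d_i|\le D$ for $i\ge1$. Then $|\beta-d_0|\le1$, and $q\|q\beta\|\ge1/(2D+2)$ for $1\le q\le2^{L-1}$.
\end{lemma}
\begin{proof}
By induction, the convergents $p_i/q_i$ satisfy $2|q_{i-1}|\le|q_i|\le(D+1)|q_{i-1}|$, and the complete quotients $\beta_i=[d_i;\ldots,d_L]$ satisfy $\frac52\le|\beta_i|\le D+\frac12$, for $1\le i\le L$. Hence for $0\le i<L$,
$$\Big|\beta-\frac{p_i}{q_i}\Big|=\frac{1}{q_i^2\,|\beta_{i+1}+q_{i-1}/q_i|}\in\Big[\frac1{(D+1)q_i^2},\frac1{2q_i^2}\Big].$$
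Given $q\le 2^{L-1}$, let $i$ be least with $|q_i|\ge q$. Then $i<L$ and $|q_i|\le(D+1)q$. Let $p\in\Z$. If $p/q=p_i/q_i$, then $q=|q_i|$ and $q|q\beta-p|\ge1/(D+1)$. Otherwise
$$q|q\beta-p|\ge q^2\Big(\frac1{q|q_i|}-\frac1{2q_i^2}\Big)\ge\frac{q}{2|q_i|}\ge\frac1{2D+2}.$$
\end{proof}

\subsection{Frames}
The group $\GL_2(\Q)$ acts on $\Q\cup\{\infty\}$ by M\"obius maps, and upper triangular matrices act as affine maps. For $j,t\in\Q$ put
$$\bw_j=\begin{pmatrix}j\\1\end{pmatrix},\qquad \Pi_j^t=I+t\begin{pmatrix}j&-j^2\\1&-j\end{pmatrix}\in\SL_2(\Q).$$
Equivalently, $\Pi_j^t\bw=\bw+t\det(\bw,\bw_j)\bw_j$ for every vector $\bw$. It follows that $\Pi_j^t\Pi_j^{t'}=\Pi_j^{t+t'}$, that
\begin{equation}\label{eqn:parabolic}
\Pi_j^t\bw_z=\bw_z+t(z-j)\bw_j,\qquad \Pi_j^t(z)=[\,j;t,z-j\,],
\end{equation}
and that for $A\in\GL_2(\Q)$,
\begin{equation}\label{eqn:conj}
A\bw_i=\rho\,\bw_j\quad\Longrightarrow\quad A\,\Pi_i^t\,A^{-1}=\Pi_j^{t\rho^2/\det A}.
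\end{equation}

A \emph{frame} is a pair $(J,N)$, where $J\subset\Q$ is finite and $N\colon J\to\Q^\times$ is a function, called the \emph{weight}. We identify a constant weight with its value. The \emph{generators} of the frame are the matrices $g_j=\Pi_j^{N(j)}$, $j\in J$. A word $g_{j_1}^{x_1}\cdots g_{j_\ell}^{x_\ell}$ is \emph{reduced} if its exponents are nonzero integers and consecutive indices are distinct. For $B,k\ge1$, let $\CC_B^k(J,N)$ be the set of points
$$g_{j_1}^{x_1}\cdots g_{j_\ell}^{x_\ell}(j_{\ell+1})\in\Q\cup\{\infty\},$$
where $\ell\ge k$, the word is reduced, $j_{\ell+1}\in J\setminus\{j_\ell\}$, and all exponents have modulus at most $B$.

A \emph{$B$-embedding} of a frame $(J',N')$ into $(J,N)$ is an upper triangular $A\in\GL_2(\Q)$ such that
\begin{enumerate}
\item[(E1)] $A$ conjugates each generator of $(J',N')$ into the group generated by the generators of $(J,N)$;
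\item[(E2)] $A\big(\CC_{B'}^k(J',N')\big)\subset\CC_{B'}^k(J,N)$ for all $k\ge1$ and $B'\ge B$.
\end{enumerate}
A composition of $B$-embeddings is a $B$-embedding, with the same $B$. A $B$-embedding remains one if $B$ is increased or points are removed from $J'$.

\subsection{Space of lattices}
Let $G=\SL_2(\R)$, let $X=G/\SL_2(\Z)$ be the space of unimodular lattices in $\R^2$, and let $m_X$ be its Haar probability measure. We give $X$ the metric induced by a right-invariant Riemannian metric on $G$, and let $G$ act diagonally on products. Put
$$a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad a=a_1,\quad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\quad v_r=\begin{pmatrix}1&0\\r&1\end{pmatrix},$$
and $U=\{u_r\}$, $V=\{v_r\}$. Then $a_tu_ra_{-t}=u_{e^tr}$. Conjugation by a quarter turn exchanges $(a,U)$ with $(a^{-1},V)$, so each statement about the first pair has a counterpart for the second.

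By Mahler's criterion, the sets $X_\varepsilon$ of lattices whose nonzero vectors all satisfy $|w|_\infty\ge\sqrt\varepsilon$ are compact. For $\beta\in\R$ let $x_\beta=u_\beta\Z^2$. The vectors of $a_tx_\beta$ are $(e^{t/2}(p+q\beta),e^{-t/2}q)$ with $p,q\in\Z$, so
\begin{equation}\label{eqn:dani}
c(\beta)>\varepsilon\quad\Longrightarrow\quad a_tx_\beta\in X_\varepsilon\ \textrm{ for all large } t.
\end{equation}

The $n$th \emph{Hecke correspondence} is $H_n=\{(g\Z^2,ga_{-\log n}\Z^2):g\in G\}$. It consists of the pairs $(x,y)$ for which $\sqrt n\,y$ is a sublattice of $x$ with cyclic quotient of order $n$. The sets $H_n$ are closed and pairwise disjoint, and the first projection $H_n\to X$ is a finite covering. Moreover,
\begin{equation}\label{eqn:heckeorbit}
(a_tx_\beta,\,a_{t-\log n}x_{n\beta})\in H_n\quad\textrm{for all } t,\beta\in\R.
\end{equation}

\subsection{Entropy}
Positive entropy of a measure will be used through the following standard result.

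\begin{theorem}[Margulis--Tomanov~{\cite[Proposition 9.2]{MT}}]\label{thm:MT}
Let $\mu\in\CM(X)$ be $a$-invariant and ergodic. There is a measurable partition $\xi$ of $X$ such that $\xi$ refines $a\xi$, the atom $\xi(x)$ of $\mu$-a.e. $x$ lies in $\{u_rx:|r|\le L(x)\}$ for some finite $L(x)$, and $H_\mu(\xi\mid a\xi)=h_\mu(a)$.
\end{theorem}

\section{Proof of Theorem~\ref{thm:counter}}\label{sec:counter}
Throughout this section $J_0=\{-6,-3,3,6\}$. We will prove the following statement about frames.

\begin{theorem}\label{thm:frames}
There are $B\ge4$ and a chain $(n_k)$ with the following property. For every $k\ge0$ there are $N_k\in\Q^\times$ and $B$-embeddings $Y_0,\ldots,Y_k$ of $(J_0,N_k)$ into $(J_0,3)$ such that, for each $i\le k$, the difference $Y_i(z)-n_iY_0(z)$ is an integer independent of $z$.
\end{theorem}

Let us first see that this implies Theorem~\ref{thm:counter}. By~\eqref{eqn:parabolic}, each point of $\CC_B^k(J_0,3)$ has the form
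$$[\,j_1;3x_1,j_2-j_1,3x_2,\ldots,3x_\ell,j_{\ell+1}-j_\ell\,],\qquad \ell\ge k,$$
where every digit after $j_1$ is an integer of modulus between $3$ and $3B$. Put $\delta=1/(6B+2)$. Given $k\ge1$, choose $z\in\CC_B^k(J_0,N_k)$ and let $\alpha_k=Y_0(z)$. By (E2) and Lemma~\ref{lemma:cf} we have $|\alpha_k|\le7$ and
$$q\|qn_i\alpha_k\|=q\|qY_i(z)\|\ge\delta\qquad(i\le k,\ 1\le q\le2^k).$$
Any limit point $\alpha$ of $(\alpha_k)$ satisfies $q\|qn_i\alpha\|\ge\delta$ for all $q$ and $i$. Finally, if $|q|_{\CD}=1/n_i$ and $q=n_iq'$, then $q|q|_{\CD}\|q\alpha\|=q'\|q'n_i\alpha\|\ge\delta$.

\subsection{Proof of Theorem~\ref{thm:frames}}
All of our embeddings come from substitutions in which the exponents of the original word never merge with other exponents.

\begin{lemma}\label{lemma:subst}
Let $(J,N)$ be a frame with generators $g_j$, let $J'\subset\Q$ be finite, and let $A\in\GL_2(\Q)$ be upper triangular. Suppose that for each $i\in J'$,
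$$A\bw_i=\rho_i\,\gamma_i\bw_{f(i)},$$
where $\rho_i\in\Q^\times$, $f(i)\in J$, and $\gamma_i$ is a word such that $\gamma_ig_{f(i)}$ is reduced. Suppose that for $i\ne i'$ the matrix $\gamma_i^{-1}\gamma_{i'}$ is given by a word $\gamma_{ii'}$ such that $g_{f(i)}\gamma_{ii'}g_{f(i')}$ is reduced. Let $B\ge 1$ bound the moduli of the exponents in all the $\gamma_i$ and $\gamma_{ii'}$. Then $A$ is a $B$-embedding of $(J',N')$ into $(J,N)$, where $N'(i)=N(f(i))\det A/\rho_i^2$.
\end{lemma}
\begin{proof}
Let $h_i$ be the generators of $(J',N')$. Applying~\eqref{eqn:conj} to $\gamma_i^{-1}A$ gives $Ah_iA^{-1}=\gamma_ig_{f(i)}\gamma_i^{-1}$, which proves (E1). It also gives
$$A\,h_{i_1}^{x_1}\cdots h_{i_\ell}^{x_\ell}(i_{\ell+1})=\gamma_{i_1}\,g_{f(i_1)}^{x_1}\,\gamma_{i_1i_2}\,g_{f(i_2)}^{x_2}\cdots g_{f(i_\ell)}^{x_\ell}\,\gamma_{i_\ell i_{\ell+1}}\big(f(i_{\ell+1})\big).$$
The word on the right is reduced, has length at least $\ell$, and does not end with the index $f(i_{\ell+1})$. Each of its exponents is one of $x_1,\ldots,x_\ell$ or has modulus at most $B$. This proves (E2).
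\end{proof}

Taking all the words empty, we see that $z\mapsto\eta z+\theta$ is a $1$-embedding of a frame on $J'$ into a frame on $\eta J'+\theta$ whose weights are divided by $\eta$.

The next lemma supplies the multipliers. Put
$$J_1=\{0\}\cup J_0\cup\{1/i:i\in J_0\}\cup\{-i-2:i\in J_0\}.$$

\begin{lemma}\label{lemma:multiplier}
Let $N\in\Q^\times$, put $M=2520N$, and suppose $M\ne\pm1$. Then
$$A_0=\begin{pmatrix}1&-M\\0&1-M^2\end{pmatrix},\qquad A_1=\begin{pmatrix}1-M&-2M\\0&1+M\end{pmatrix}$$
are both $2835$-embeddings of $(J_0,N(1-M^2))$ into $(J_1,N)$, and
\begin{equation}\label{eqn:multiple}
A_1(z)=(1-M)^2A_0(z)-M.
\end{equation}
\end{lemma}
\begin{proof}
Equation~\eqref{eqn:multiple} follows from $(1-M)(z-M)-M(1+M)=(1-M)z-2M$. For $i\in J_0$, formula~\eqref{eqn:parabolic} gives
$$\Pi_0^M\,\Pi_{1/i}^{Mi^2/(1-i^2)}\bw_i=\Pi_0^M\begin{pmatrix}i-M\\1-iM\end{pmatrix}=\begin{pmatrix}i-M\\1-M^2\end{pmatrix}=A_0\bw_i,$$
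$$\Pi_{-i-2}^{M/(2i+2)}\bw_i=\bw_i+M\bw_{-i-2}=A_1\bw_i.$$
Both matrices have determinant $1-M^2$. We apply Lemma~\ref{lemma:subst} with $f(i)=i$, $\rho_i=1$, and respectively
$$\gamma_i=g_0^{2520}g_{1/i}^{2520\,i^2/(1-i^2)}\qquad\textrm{and}\qquad\gamma_i=g_{-i-2}^{2520/(2i+2)}.$$
The exponents are nonzero integers of modulus at most $2835$, and $\gamma_ig_i$ is reduced. The word $g_i\gamma_{ii'}g_{i'}$ has indices $i,1/i,1/i',i'$ in the first case and $i,-i-2,-i'-2,i'$ in the second, so it is reduced as well.
\end{proof}

To use Lemma~\ref{lemma:multiplier} repeatedly, we must embed a frame on $J_1$ into a frame on $J_0$. We do this by pulling frames back under quadratic maps. Let $\iota$ be a M\"obius map over $\Q$ of order two which fixes a point $\zeta\in\Q$. In the coordinate $x=1/(z-\zeta)$ it has the form $x\mapsto b-x$. Define
\begin{equation}\label{eqn:phi}
\varphi(z)=\frac1{x(x-b)}=\frac{(z-\zeta)^2}{1-b(z-\zeta)}.
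\end{equation}
The fibers of $\varphi$ are the orbits of $\iota$. In particular $\varphi^{-1}(0)=\{\zeta\}$ and $\varphi^{-1}(\infty)=\{\infty,\iota(\infty)\}$.

\begin{lemma}\label{lemma:quadratic}
Let $T\subset\Q$ be a finite set containing $0$, let $\omega\in\Q\setminus T$, and put
$$S=\{z\in\Q:\varphi(z)\in T\setminus\{0\}\},\qquad S_*=\{z\in\Q:\varphi(z)=\omega\}.$$
There is a constant $B$, depending only on $\varphi$, $T$ and $\omega$, with the following property. Every frame on $T\cup\{\omega\}$ whose weight is constant on $T$ receives a $B$-embedding from a frame on $S\cup S_*$ whose weight is constant on $S$.
\end{lemma}
\begin{proof}
After a translation we may assume $\zeta=0$. For $i\in S\cup S_*$ write $s_i=\varphi(i)$. Then $i\ne0$ and $1/i-i/s_i=b$. For $i\in S$ put
$$y_i=\frac{\omega i}{s_i(s_i-\omega)}.$$
Let $C_0\ge1$ be a common denominator of all the numbers $1/i$ and $y_i$. If $N$ is the weight on $T$, choose $C\in\{C_0,2C_0,3C_0\}$ so that $M=CN$ satisfies $Q:=1+\omega bM-\omega M^2\ne0$. Define
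$$A=\begin{pmatrix}-\omega M&\omega\\0&Q\end{pmatrix},\qquad \mathbf{p}_i=\bw_\omega-\frac{\omega iM}{s_i}\,\bw_{s_i}=\begin{pmatrix}\omega-\omega iM\\1-\omega iM/s_i\end{pmatrix}.$$
The matrix $\Pi_0^{M/i}$ adds $M/i$ times the first coordinate to the second. Since $1/i-i/s_i=b$, we get $\Pi_0^{M/i}\mathbf{p}_i=A\bw_i$.

For $i\in S$ we have $\mathbf{p}_i=\Pi_{s_i}^{y_iM}\bw_\omega$ by~\eqref{eqn:parabolic}. For $i\in S_*$ we have $\mathbf{p}_i=(1-iM)\bw_\omega$, and $1-iM\ne0$ because $A$ is invertible. So $A\bw_i=\rho_i\gamma_i\bw_\omega$, where
$$\gamma_i=g_0^{C/i}g_{s_i}^{Cy_i},\ \ \rho_i=1\quad(i\in S),\qquad\gamma_i=g_0^{C/i},\ \ \rho_i=1-iM\quad(i\in S_*).$$
For $i\ne i'$ take
$$\gamma_{ii'}=g_{s_i}^{-Cy_i}\,g_0^{C/i'-C/i}\,g_{s_{i'}}^{Cy_{i'}},$$
omitting the first factor if $i\in S_*$ and the last if $i'\in S_*$. The middle exponent is nonzero, $\omega\ne0$, and $s_i\notin\{0,\omega\}$ for $i\in S$. Hence $\gamma_ig_\omega$ and $g_\omega\gamma_{ii'}g_\omega$ are reduced. Their exponents are bounded independently of the weights, so Lemma~\ref{lemma:subst} gives the result.
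\end{proof}

Call a finite set $S\subset\Q$ \emph{available} if there is a $B$ such that, for every $N\in\Q^\times$, some frame on $S$ with constant weight has a $B$-embedding into $(J_0,N)$. Call $S$ \emph{extendable} if there are $\omega\in\Q\setminus S$ and $B$ such that, for every $N\in\Q^\times$, some frame on $S\cup\{\omega\}$ whose weight is constant on $S$ has a $B$-embedding into $(J_0,N)$.

Both properties pass to subsets and are invariant under rational affine maps. Extendable sets are available, and proper subsets of available sets are extendable. The set $J_0$ is available.

\begin{proposition}\label{prop:available}
Every finite subset of $\Q$ is extendable, and hence available.
\end{proposition}
\begin{proof}
Say that a pair $(\iota,\zeta)$ as above is \emph{admissible} for $S$ if $\zeta\notin S$ and $\iota(\infty)\notin S$. In that case $S^\flat=\varphi(S)\cup\{0\}$ is a subset of $\Q$, and Lemma~\ref{lemma:quadratic} with $T=S^\flat$ gives two rules.
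\begin{enumerate}
\item[(R1)] If $S^\flat$ is extendable, then $S\cup\iota(S)$ is available. If in addition $\iota(S)\ne S$, then $S$ is extendable.
\item[(R2)] If $z\in\Q$, $\varphi(z)\notin S^\flat\cup\{\infty\}$, and $S^\flat\cup\{\varphi(z)\}$ is available, then $S$ is extendable.
\end{enumerate}
For distinct $z_1,z_2,\zeta\in\Q$ there is a unique involution which fixes $\zeta$ and exchanges $z_1$ with $z_2$. It has $b=1/(z_1-\zeta)+1/(z_2-\zeta)$, and~\eqref{eqn:phi} gives
\begin{equation}\label{eqn:F}
F(z):=\frac{(z-z_1)(z-z_2)}{(z-\zeta)^2}=1-\frac{\varphi(z_1)}{\varphi(z)}.
\end{equation}
Thus the M\"obius map $\psi(s)=1-\varphi(z_1)/s$ sends $S^\flat$ to $F(S)\cup\{\infty\}$, and sends $\infty$ to $1$.

\smallskip
\emph{Step 1: three points.} It suffices to treat $S_\lambda=\{0,1,\lambda\}$ for $\lambda\in\Q\setminus\{0,1\}$. The set $S_4$ is extendable, since $\{0,1,3,4\}$ is an affine image of $J_0$.

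Take $z_1=1$ and $z_2=\lambda$, so that $F(0)=\lambda/\zeta^2$. Suppose that
\begin{equation}\label{eqn:zeta}
\zeta\notin S_\lambda,\qquad\zeta^2\ne\lambda,\qquad\zeta(1+\lambda)\ne2\lambda.
\end{equation}
The first two conditions give admissibility. The third says that $\iota(0)\ne0$, so $\iota(S_\lambda)\neq S_\lambda$. The set $S_\lambda^\flat$ is a multiple of $\{0,1,(1-\lambda/\zeta^2)^{-1}\}$, and is therefore affinely equivalent to both $S_{1-\lambda/\zeta^2}$ and $S_{\lambda/\zeta^2}$. By (R1), $S_\lambda$ is extendable if either of these is.

If $\lambda=r^2$ with $r>0$ rational, then $\zeta=-r/2$ satisfies~\eqref{eqn:zeta} and $\lambda/\zeta^2=4$, so $S_\lambda$ is extendable. For general $\lambda$, the number $1-\lambda/\zeta^2$ is a square whenever $\zeta=(r^2+\lambda)/(2r)\neq 0$ with $r\in\Q^\times$. All but finitely many of these $\zeta$ satisfy~\eqref{eqn:zeta}, which reduces us to the previous case.

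\smallskip
\emph{Step 2: symmetric sets.} Call $S=\{z_1,z_2,z_3,z_4\}\subset\Q$ \emph{symmetric} if, for some labelling of its four points, there is an involution $\iota$ with both fixed points in $\Q\cup\{\infty\}$ which exchanges $z_1$ with $z_2$ and $z_3$ with $z_4$. Let $\zeta$ be a finite fixed point of $\iota$. Then $(\iota,\zeta)$ is admissible and $S^\flat$ has three points. By Step 1 and (R1), every symmetric set is available.

To see that $S$ is extendable, put $\tau=F(z_3)=F(z_4)\notin\{0,1\}$, so that $\psi(S^\flat)=\{0,\tau,\infty\}$. Comparing roots and leading coefficients gives
$$\tau(\tau-F(z))=\tau(\tau-1)\frac{(z-z_3)(z-z_4)}{(z-\zeta)^2}.$$
This is a nonzero square for infinitely many $z\in\Q$, because $(z-z_3)/(z-z_4)$ takes every rational value except $1$. Choose such a $z$ outside $S\cup\{\zeta,\iota(\infty)\}$. The involution $x\leftrightarrow x'$ defined by
$$(\tau-x)(\tau-x')=\tau(\tau-F(z))$$
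has rational fixed points, and it exchanges $\tau$ with $\infty$ and $0$ with $F(z)$. Conjugating by $\psi$, we see that $S^\flat\cup\{\varphi(z)\}$ is symmetric, hence available. By (R2), $S$ is extendable.

\smallskip
\emph{Step 3: induction.} Let $S=\{z_1,\ldots,z_n\}$ with $n\ge4$, and assume that all smaller sets are extendable. Let $\iota$ fix $\zeta$ and exchange $z_1$ with $z_2$. Put $z_\infty=\infty$ and
$$r_j=1-F(z_j)/F(z_3)\qquad(j\in\{4,\ldots,n,\infty\}).$$
These are rational functions of $\zeta$. We have $r_4=1-\kappa\big(\frac{z_3-\zeta}{z_4-\zeta}\big)^2$ with $\kappa\in\Q^\times$ independent of $\zeta$. The conic $1-\kappa x^2=y^2$ has a rational point, so $r_4$ is a nonzero square for infinitely many $\zeta\in\Q$. We choose one such $\zeta\notin S$ for which
\begin{enumerate}
\item[(i)] $\iota(z_j)\notin S\cup\{\infty\}$ for $3\le j\le n$;
\item[(ii)] $r_ir_j\ne r_4$ for all $i,j\in\{5,\ldots,n,\infty\}$, equal or not.
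\end{enumerate}
Each condition excludes only finitely many $\zeta$. For (i), this is because $\iota$ is determined by its values at $z_1,z_2,z_j$ and has only two fixed points. For (ii), it is because $r_4$ has a pole at $\zeta=z_4$ while the other $r_j$ do not.

By (i), the pair $(\iota,\zeta)$ is admissible, $\iota(S)\ne S$, and $S'=S^\flat$ has exactly $n$ points. By (R1) it suffices to show that $S'$ is extendable. In the coordinate $x=1-\psi(s)/F(z_3)$, the set $S'$ becomes
$$\{0,\infty,1,r_4,r_5,\ldots,r_n\},$$
and the point $s=\infty$ becomes $r_\infty$. Let $\iota'$ be the involution given in this coordinate by $x\mapsto r_4/x$. It has rational fixed points, and it exchanges $0$ with $\infty$ and $1$ with $r_4$.

If $n=4$, then $S'$ is symmetric and Step 2 applies. If $n\ge5$, then by (ii) the map $\iota'$ sends each of $r_5,\ldots,r_n,r_\infty$ outside the displayed set. So $\iota'$, together with a finite fixed point, is admissible for $S'$ and does not preserve $S'$. The set $(S')^\flat$ has $2+(n-4)+1=n-1$ points. By the induction hypothesis and (R1), $S'$ is extendable.
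\end{proof}

We can now carry out the iteration. By Proposition~\ref{prop:available}, the set $J_1$ is available. Fix a corresponding constant $B\ge2835$. For $k=0$ take $N_0=3$, $n_0=1$ and $Y_0=I$.

Suppose $n_0,\ldots,n_k$, $N_k$ and $Y_0,\ldots,Y_k$ have been constructed. Choose $N\in\Q^\times$ and a $B$-embedding $E$ of $(J_1,N)$ into $(J_0,N_k)$, and write $Y_kE(z)=\eta z+\theta$. The generators of $(J_0,3)$ lie in $\SL_2(\Z)$. So by (E1) and~\eqref{eqn:conj}, we have $\Pi_{\eta j+\theta}^{N/\eta}\in\SL_2(\Z)$ for all $j\in J_1$. In particular,
$$\frac N\eta(\eta j+\theta)\in\Z\quad\textrm{and}\quad\frac N\eta(\eta j+\theta)^2\in\Z\qquad(j=0,\pm3).$$
Taking differences shows that $3N$, $12N\theta$ and $18N\eta$ are integers. Hence $M=2520N$ satisfies
\begin{equation}\label{eqn:integral}
M,\ M\theta,\ M\eta\in\Z,\qquad|M|\ge840.
\end{equation}
With $A_0,A_1$ from Lemma~\ref{lemma:multiplier}, define
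$$n_{k+1}=(1-M)^2n_k,\qquad N_{k+1}=N(1-M^2),$$
$$Y_i'=Y_iEA_0\quad(i\le k),\qquad Y_{k+1}'=Y_kEA_1.$$
Each $Y_i'$ is a $B$-embedding of $(J_0,N_{k+1})$ into $(J_0,3)$. For $i\le k$, the difference $Y_i'(z)-n_iY_0'(z)$ is the same integer as before. By~\eqref{eqn:multiple},
$$Y_{k+1}'(z)=(1-M)^2\,Y_k'(z)-(M-2)M\theta-M\eta.$$
By~\eqref{eqn:integral}, it follows that $Y_{k+1}'(z)-n_{k+1}Y_0'(z)$ is an integer independent of $z$, and that $n_{k+1}$ is a proper multiple of $n_k$. This completes the induction and proves Theorem~\ref{thm:frames}.

\section{Proof of Theorem~\ref{thm:entropy}}\label{sec:entropy}
Theorem~\ref{thm:entropy} will follow from a statement about measures on Hecke correspondences.

\begin{theorem}\label{thm:hecke}
Let $\mu\in\CM(X)$ be $a$-invariant and ergodic with $h_\mu(a)>0$. For each $n$ in an infinite set of positive integers, let $\lambda_n\in\CM(H_n)$ be $a$-invariant with first marginal $\mu$. Then $\lambda_n\to\mu\times m_X$ in the weak* topology as $n\to\infty$.
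\end{theorem}

We begin with the reduction. Let $\Omega(\alpha)$ be the set of limit points of $a_tx_\alpha$ as $t\to+\infty$. The following lemma is standard; compare~\cite{BBEK,EK}.

\begin{lemma}\label{lemma:omega}
If $\alpha$ is badly approximable and $h(\alpha)>0$, then $\Omega(\alpha)$ carries an ergodic $a$-invariant probability measure of positive entropy.
\end{lemma}
\begin{proof}
We may assume $\alpha=[0;b_1,b_2,\ldots]$, with convergents $p_k/q_k$. Put $\alpha_k=[0;b_{k+1},b_{k+2},\ldots]$ and $\theta_k=|q_k\alpha-p_k|$, so that $\alpha_k=\theta_k/\theta_{k-1}$. The set $Y=\overline{\{a_tx_\alpha:t\ge0\}}$ is compact by~\eqref{eqn:dani}. For even $k$, the vectors $(\theta_{k-1},-q_{k-1})$ and $(\theta_k,q_k)$ form a basis of $x_\alpha$ of determinant $1$. Applying $a_t$ with $e^{-t/2}=\theta_{k-1}$ shows that
$$y_k:=v_{s_k}u_{\alpha_k}\Z^2\in Y,\qquad\textrm{where } s_k=-q_{k-1}\theta_{k-1}\in[-1,0].$$

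Since the $b_i$ are bounded, there is an integer $C$ such that $|\alpha_k-\alpha_{k'}|\ge e^{-C\ell}$ whenever $\alpha_k$ and $\alpha_{k'}$ differ in one of their first $\ell$ partial quotients. Every block of length $\ell-1$ is a prefix or a suffix of a block $b_{k+1}\cdots b_{k+\ell}$ with $k$ even. So there are at least $p(\ell-1,\alpha)/2$ even indices $k$ for which the $\alpha_k$ are $e^{-C\ell}$-separated.

Fix $\delta\in(0,1)$ such that $g\mapsto gy$ is injective on $\{|g-I|_\infty\le3\delta\}$ for all $y\in Y$. We have $y_{k'}=gy_k$ with $g=v_{s_{k'}}u_{\alpha_{k'}-\alpha_k}v_{-s_k}$. Keeping only a fixed positive proportion of our indices, we may assume that $|g-I|_\infty<\delta$ for any two of them. The upper right entry of $g$ is $\alpha_{k'}-\alpha_k$, and conjugation by $a$ increases $|g-I|_\infty$ by a factor of at most $e$. So $\delta\le|a^jga^{-j}-I|_\infty\le e\delta$ for some $0\le j\le C\ell$. For this $j$, the distance from $a^jy_k$ to $a^jy_{k'}$ is at least a positive constant independent of $\ell$.

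Hence $a\colon Y\to Y$ has topological entropy at least $h(\alpha)/C$. The variational principle gives an ergodic measure of positive entropy on $Y$, and by invariance it is carried by $\bigcap_{k\ge0}a^kY=\Omega(\alpha)$.
\end{proof}

Assume Theorem~\ref{thm:hecke}. Let $\alpha$ be as in Theorem~\ref{thm:entropy} and let $\mu$ be given by Lemma~\ref{lemma:omega}. Suppose that $c(n\alpha)>\varepsilon>0$ for infinitely many $n$. For each such $n$, let $\Omega_n$ be the set of limit points of $(a_tx_\alpha,a_{t-\log n}x_{n\alpha})$ as $t\to+\infty$. By~\eqref{eqn:dani} and~\eqref{eqn:heckeorbit}, $\Omega_n$ is a compact $a$-invariant subset of $H_n\cap(X\times X_\varepsilon)$ which projects onto $\Omega(\alpha)$. Lifting $\mu$ to $\Omega_n$ and averaging under $a$, we obtain an $a$-invariant $\lambda_n\in\CM(\Omega_n)$ with first marginal $\mu$. Theorem~\ref{thm:hecke} then gives $m_X(X_\varepsilon)=1$, which is false. This proves Theorem~\ref{thm:entropy}.

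\subsection{Proof of Theorem~\ref{thm:hecke}}
Fix $\mu$, and let $\xi$ be the partition from Theorem~\ref{thm:MT}. For $\mu$-a.e. $x$ the map $r\mapsto u_rx$ is injective, since otherwise $a^{-k}x$ diverges. So the conditional measure of $\mu$ on $\xi(x)$ is the image under this map of a compactly supported $\sigma_x\in\CM(\R)$. For $k\ge0$, the conditional measure $\mu_x^k$ on the atom of $a^k\xi$ corresponds in the same way to
$$\sigma_x^k:=\textrm{the image of }\sigma_{a^{-k}x}\textrm{ under } r\mapsto e^kr.$$

\begin{lemma}\label{lemma:good}
For every $\eta>0$ there are $L\ge1$, $\kappa\in(0,1)$ and a Borel set $F\subset X$ with $\mu(F)>1-\eta$ and the following property. For $x\in F$, the measure $\sigma_x$ is supported in $[-L,L]$, and
$$\sigma_x\{r:|Q(r)|<\kappa|Q|_\infty\}\le\eta$$
for every real polynomial $Q$ of degree at most two.
\end{lemma}
\begin{proof}
The function $p(x)=\mu_x^0(\{x\})$ satisfies $p(a^{-1}x)=\mu_x^1(\{x\})=p(x)\mu_x^1(\xi(x))\le p(x)$, so it is a.e. constant by ergodicity. If the constant were positive, then $\mu_x^1(\xi(x))=1$ a.e., contradicting $H_\mu(\xi\mid a\xi)>0$. So $\sigma_x$ has no atoms for a.e. $x$. For such $x$, compactness of the set $\{|Q|_\infty=1\}$ shows that $\sigma_x\{|Q|<\kappa\}\to0$ as $\kappa\to0$, uniformly on that set. Now take $L$ large and $\kappa$ small.
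\end{proof}

Let $Z$ be $X$ or $X\times X$. An \emph{equivariant family} on $Z$ is a Borel map $x\mapsto\nu_x\in\CM(Z)$ for which there is a set $X'\subset X$ of full $\mu$-measure such that
$$\nu_{gx}=g\nu_x\quad\textrm{whenever } g\in\{a\}\cup U\cup V\textrm{ and } x,gx\in X'.$$
Averages of equivariant families are equivariant, and so are their a.e. limits in $\CM(Z)$. If $(\nu_x)$ is equivariant on $X$, then $(\nu_x\times\nu_x)$ is equivariant on $X\times X$.

The \emph{mean} $\overline\nu=\int\nu_x\,d\mu$ of an equivariant family is $a$-invariant. Moreover, the measure $\lambda=\int\delta_x\times\nu_x\,d\mu$ satisfies
\begin{equation}\label{eqn:stationary}
\iint f(u_rx,u_rz)\,d\sigma_x(r)\,d\lambda(x,z)=\int f\,d\lambda
\end{equation}
for every bounded Borel $f$. Indeed, with $\Phi(x)=\int f(x,z)\,d\nu_x(z)$, the left side equals $\iint\Phi(u_rx)\,d\sigma_x(r)\,d\mu(x)=\int\Phi\,d\mu$.

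\begin{lemma}\label{lemma:equivariant}
Write $\lambda_n=\int\delta_x\times\nu_x^n\,d\mu$. Then $(\nu_x^n)$ is an equivariant family on $X$.
\end{lemma}
\begin{proof}
By uniqueness of disintegration, $\nu_{ax}^n=a\nu_x^n$ on an invariant set $X_0$ of full measure, on which we may assume that $\nu_x^n$ is carried by the fiber of $H_n$ over $x$. Choose a compact $K\subset X_0$ with $\mu(K)>1/2$ on which $x\mapsto\nu_x^n$ is continuous. As $H_n\to X$ is a finite covering commuting with $G$, the masses of the atoms of $\nu_x^n$ vary continuously over $K$. So the total variation distance between $\nu_{gx}^n$ and $g\nu_x^n$ tends to $0$ as $g\to I$, uniformly over $x$ with $x,gx\in K$.

Let $X'$ be the set of $x\in X_0$ whose forward and backward orbits visit $K$ with frequency $\mu(K)$. Suppose $x,u_rx\in X'$, and put $x_k=a^{-k}x$ and $g_k=u_{e^{-k}r}$. Then $x_k$ and $g_kx_k=a^{-k}u_rx$ both lie in $K$ for infinitely many $k\ge0$. The total variation distance between $\nu_{u_rx}^n$ and $u_r\nu_x^n$ equals that between $\nu_{g_kx_k}^n$ and $g_k\nu_{x_k}^n$, so it is zero. The argument for $V$ uses forward orbits.
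\end{proof}

The next lemma is what allows us to pass to the limit in $n$. Its constants depend on $\mu$ but not on the family. Let $\Delta$ be the diagonal of $X\times X$.

\begin{lemma}\label{lemma:nonconc}
Let $\eta>0$.
\begin{enumerate}
\item There is $\varepsilon>0$ such that $\overline\nu(X\setminus X_\varepsilon)\le8\eta$ for every equivariant family $(\nu_x)$ on $X$.
\item For each compact $C\subset X$ there is an open $O\subset X\times X$ containing $\{(y,y):y\in C\}$ such that $\overline\nu(O\setminus\Delta)\le8\eta$ for every equivariant family $(\nu_x)$ on $X\times X$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), let $W=\R^2$ and let $S(y)$ be the set of primitive vectors of the lattice $y$. In case (2), let $W=\mathfrak{sl}_2(\R)$ with the adjoint action, and let $S(y,y')=\{w\ne0:\exp(w)y=y'\}$. In both cases $S(gz)=gS(z)$. For $R\ge1$, let $I_R$ be the Borel set of $z\in Z$ for which some $w\in S(z)$ satisfies
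$$|w'|_\infty>R|w|_\infty\quad\textrm{for all } w'\in S(z)\setminus\{\pm w\}.$$
This vector $w=w(z)$ is unique up to sign.

It suffices to find $R$ such that $\overline\nu(I_R)\le8\eta$ for all equivariant families. Indeed, in case (1) two independent lattice vectors satisfy $2|w|_\infty|w'|_\infty\ge1$, so $X\setminus X_\varepsilon\subset I_R$ when $2R\varepsilon<1$. In case (2), take a bounded open $C'\supset C$, and a small $\delta$ such that $w\mapsto\exp(w)y$ is an open embedding of $\{|w|_\infty<\delta\}$ for all $y\in C'$. Then $O=\{(y,\exp(w)y):y\in C',\ |w|_\infty<\delta/R\}$ is open and $O\setminus\Delta\subset I_R$.

Let $w_+$ and $w_-$ be the coordinates of $w$ that are expanded and contracted by $a$. The function $Q_w(r)=(u_rw)_+$ is $w_++w_-r$ in case (1). In case (2) it is $w_+-2w_0r-w_-r^2$, where $w_0$ is the upper left entry of $w$. So $|Q_w|_\infty\ge|w|_\infty$. Take $L$ and $\kappa$ which work both in Lemma~\ref{lemma:good} and in its counterpart for $V$. Let $M\ge1$ bound the operator norms of $u_r$ and $v_r$ on $W$ for $|r|\le L$. Put $\theta=\kappa/M$ and
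$$D_\pm=\{z\in I_{M^2}:|w(z)_\pm|<\theta|w(z)|_\infty\}.$$
If $|r|\le L$ and $u_rz\in D_+$, then $z\in I_1$ and $w(u_rz)=\pm u_rw(z)$, so $|Q_{w(z)}(r)|<\kappa|Q_{w(z)}|_\infty$. Hence $\sigma_x\{r:u_rz\in D_+\}\le\eta$ for all $x\in F$ and all $z$. By~\eqref{eqn:stationary} we get $\overline\nu(D_+)\le2\eta$. Using $V$ in place of $U$ gives $\overline\nu(D_-)\le2\eta$.

Choose an integer $T\ge2+4\log(1/\theta)$ and put $R=M^2e^{2T}$. If $z\in I_R$, then for the integers $0\le t<T$ we have $a^tz\in I_{M^2}$ and $w(a^tz)=\pm a^tw(z)$. On $I_{M^2}\setminus(D_+\cup D_-)$ the ratio $|w_+/w_-|$ lies in $[\theta,1/\theta]$, and each application of $a$ multiplies this ratio by at least $e$. So $a^tz\in D_+\cup D_-$ for at least $T/2$ values of $t$. By invariance, $\frac T2\,\overline\nu(I_R)\le4\eta T$.
\end{proof}

We next obtain invariance from pairs of nearby points in one fiber.

\begin{proposition}\label{prop:drift}
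Let $\lambda=\int\delta_x\times\nu_x\,d\mu\in\CM(X\times X)$ be $a$-invariant and satisfy~\eqref{eqn:stationary}. Suppose that for $\mu$-a.e. $x$, every $U$-orbit is $\nu_x$-null. Then $\nu_x$ is $U$-invariant for $\mu$-a.e. $x$.
\end{proposition}
\begin{proof}
For $z=(x,y)$ and $g\in G$ write $gz=(gx,gy)$ and $\tilde gz=(x,gy)$. We must show that $\lambda$ is invariant under every $\tilde u_s$.

\smallskip
\emph{Step 1: averaging along $U$.} Define $P_kf(z)=\int f(u_rz)\,d\sigma_x^k(r)$. By~\eqref{eqn:stationary} and $a$-invariance, each $P_k$ preserves $\lambda$. Let $\CB_k$ be the $\sigma$-algebra of Borel sets $A$ such that $1_A(u_rz)=1_A(z)$ for $\lambda$-a.e. $z$ and $\sigma_x^k$-a.e. $r$. It contains the Borel null sets.

Let $j\ge k$. For $\mu$-a.e. $x$ and $\sigma_x^k$-a.e. $r$ we have $\mu_{u_rx}^j=\mu_x^j$, so $\sigma_{u_rx}^j$ is the translate of $\sigma_x^j$ by $-r$. Hence $P_jf$ is $\CB_k$-measurable. Also $P_k(1_Af)=1_AP_kf$ a.e. for $A\in\CB_k$. It follows that $P_k$ is conditional expectation on $\CB_k$, and that $\CB_{k+1}\subset\CB_k$. By the reverse martingale theorem, the weak* limit
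$$E(z)=\lim_{k\to\infty}\int\delta_{u_rz}\,d\sigma_x^k(r)$$
exists a.e. and satisfies $\int E(z)\,d\lambda=\lambda$. In particular $E(z)$ is a probability measure a.e. We regard $E$ as defined wherever this limit exists and is a probability measure. On this domain,
\begin{equation}\label{eqn:E}
E(az)=aE(z),\qquad E(\tilde u_sz)=\tilde u_sE(z).
\end{equation}
Moreover, $E(u_rz)=E(z)$ for a.e. $z$, every $k$, and $\sigma_x^k$-a.e. $r$.

The closed subgroups $\Sigma(z)=\{s\in\R:\tilde u_sE(z)=E(z)\}$ satisfy $\Sigma(az)=e\,\Sigma(z)$. By Poincar\'e recurrence, $\Sigma(z)$ is $\{0\}$ or $\R$ for a.e. $z$. It therefore suffices to show that $A=\{z:\Sigma(z)=\{0\}\}$ is null.

Suppose not. The set $A$ is $a$-invariant and belongs to $\CB_0$. So the normalized restriction of $\lambda$ to $A$ satisfies all the hypotheses of the proposition, its first marginal being $\mu$ by ergodicity. The definition of $E$ does not involve $\lambda$, so we may assume $\lambda(A)=1$.

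\smallskip
\emph{Step 2: choosing pairs.} Choose a compact $K\subset A$ with $\lambda(K)>1-10^{-3}$ on which $E$ is continuous. Let $K_1$ be the set of $z=(x,y)\in K$ such that
$$\sigma_x^k\{r:u_rz\in K\textrm{ and } E(u_rz)=E(z)\}\ge9/10\quad\textrm{for all } k\ge0.$$
By Doob's maximal inequality, $\lambda(K_1)>0.98$. Let $K_2$ be the set of $z$ such that, for every $T\ge1$, at most $T/10$ of the points $a^{-t}z$, $0\le t<T$, lie outside $K_1$. By the maximal ergodic theorem, $\lambda(K_2)>0$.

Take $F,L,\kappa$ from Lemma~\ref{lemma:good} with $\eta=1/10$. Fix $x$ such that $Y=\{y:(x,y)\in K_2\}$ has positive $\nu_x$-measure, all $U$-orbits are $\nu_x$-null, and the backward orbit of $x$ visits $F$ with frequency $\mu(F)$. Then $Y$ meets uncountably many $U$-orbits. So there are pairs $y,gy\in Y$ with $g\notin U$ and $g$ arbitrarily close to $I$.

\smallskip
\emph{Step 3: shearing.} For such a pair write $g=(g_{ij})$, $b=g_{22}-g_{11}$ and $d=g_{21}$. Since $g\notin U$ is close to $I$, we have $(b,d)\ne(0,0)$. For an integer $t\ge0$, let $k(t)$ be the largest integer $k$ with
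$$\max\big(|b|e^k,\ |d|e^{t+2k}\big)\le1.$$
Put $T=k(0)$, so that $T\to\infty$ as $g\to I$. The function $k(t)$ is nonincreasing and $k(t+2)\ge k(t)-1$. So for $0\le t<T$ we have $k(t)\ge T/2$, and the map $t\mapsto t+k(t)$ is at most two-to-one with values in $[0,2T)$. We claim that for large $T$ some $0\le t<T$ satisfies
$$z:=a^{-t}(x,y)\in K_1,\qquad z':=a^{-t}(x,gy)\in K_1,\qquad a^{-t-k(t)}x\in F.$$
Indeed, the three conditions fail for at most $T/10$, $T/10$ and $4T/10$ values of $t$ respectively.

Fix such a $t$ and put $k=k(t)$. The polynomial $Q(\rho)=be^k\rho-de^{t+2k}\rho^2$ satisfies $e^{-2}\le|Q|_\infty\le1$. The measure $\sigma_{a^{-t}x}^k$ is the image of $\sigma_{a^{-t-k}x}$ under $\rho\mapsto e^k\rho$. So by the definitions of $F$ and $K_1$, there is $r=e^k\rho$ such that
$$|\rho|\le L,\qquad\kappa e^{-2}\le|Q(\rho)|\le2L^2,$$
$$u_rz,\,u_rz'\in K,\qquad E(u_rz)=E(z),\qquad E(u_rz')=E(z').$$
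We have $z'=\tilde g_1z$ and $u_rz'=\tilde g_2u_rz$, where $g_1=a^{-t}ga^t$ and
$$g_2=u_rg_1u_{-r}=\begin{pmatrix}g_{11}+de^{t+k}\rho&e^{-t}g_{12}+Q(\rho)\\de^t&g_{22}-de^{t+k}\rho\end{pmatrix}.$$

Now let $g\to I$ along a sequence of pairs. Since $|d|e^{t+k}\le e^{-k}\to0$, we have $g_1\to I$. Along a subsequence, $g_2\to u_s$ with $s\ne0$, the points $z$ and $z'$ tend to a common limit $z_\infty\in K$, and $u_rz$ tends to some $z_*\in K$. Then $u_rz'\to\tilde u_sz_*\in K$. By continuity of $E$ on $K$ and by~\eqref{eqn:E},
$$E(z_*)=E(z_\infty)=E(\tilde u_sz_*)=\tilde u_sE(z_*).$$
This contradicts $z_*\in A$.
\end{proof}

We now finish the proof of Theorem~\ref{thm:hecke}. By Lemmas~\ref{lemma:equivariant} and~\ref{lemma:nonconc}(1), the sequence $(\lambda_n)$ is tight. Let $\lambda=\int\delta_x\times\nu_x\,d\mu$ be the limit of a subsequence. We must show that $\nu_x=m_X$ a.e.

Along this subsequence, for each $f\in C_c(X)$, the functions $x\mapsto\nu_x^n(f)$ converge weakly in $L^2(\mu)$ to $x\mapsto\nu_x(f)$. Apply the Banach--Saks theorem in a weighted direct sum of copies of $L^2(\mu)$, indexed by a countable dense set of functions $f$. We obtain indices $n(1)<n(2)<\cdots$ such that, along a sequence of integers $J\to\infty$,
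$$\tau_x^J:=\frac1J\sum_{j=1}^J\nu_x^{n(j)}\longrightarrow\nu_x\quad\textrm{for }\mu\textrm{-a.e. } x.$$
In particular $(\nu_x)$ is an equivariant family.

Consider the laws of two independent points in one fiber,
$$\rho^J=\int\tau_x^J\times\tau_x^J\,d\mu,\qquad\rho=\int\nu_x\times\nu_x\,d\mu.$$
The sets $H_n$ are disjoint, so the measures $\nu_x^{n(j)}$ have disjoint supports and $\rho^J(\Delta)\le1/J$. Given $\eta$ and $C$, the open set $O$ of Lemma~\ref{lemma:nonconc}(2) therefore satisfies $\rho^J(O)\le8\eta+1/J$. Since $\rho^J\to\rho$, we get $\rho(O)\le8\eta$. As $\eta$ and $C$ are arbitrary, $\rho(\Delta)=0$.

The two points of a pair $(y,u_sy)\notin\Delta$ approach each other under $a^{-k}$, so such a pair is not recurrent. Since $\rho$ is $a$-invariant, it follows that $\rho\{(y,y'):y'\in Uy\}=0$. Thus for a.e. $x$ every $U$-orbit is $\nu_x$-null, and $\nu_x$ is $U$-invariant by Proposition~\ref{prop:drift}. The same argument with $(a^{-1},V)$ shows that $\nu_x$ is $V$-invariant. As $U$ and $V$ generate $G$, we conclude that $\nu_x=m_X$ for $\mu$-a.e. $x$.

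\section{Corollaries}\label{sec:cor}
\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
The first set is nonempty by Theorem~\ref{thm:counter}, and it is contained in the set $\CE$ of $\alpha$ for which~\eqref{eqn:lagrange} fails. So it suffices to show that $\CE$ has packing dimension zero.

Since $c(n\alpha)\le nc(\alpha)$, every $\alpha\in\CE$ is badly approximable, and then $h(\alpha)=0$ by Theorem~\ref{thm:entropy}. Fix $\varepsilon>0$. For each $\alpha\in\CE$ there are $\ell\ge1$ and a set $\CW$ of at most $2^{\varepsilon\ell}$ blocks of length $\ell$ such that $\alpha\in\Z+C(\CW)$. Here $C(\CW)$ is the set of numbers in $(0,1)$ whose sequence of partial quotients is a concatenation of blocks from $\CW$. For each $k$, the set $C(\CW)$ is covered by at most $2^{\varepsilon k\ell}$ intervals of length $2^{1-k\ell}$, so its upper box dimension is at most $\varepsilon$. There are only countably many sets $\CW$. Hence $\CE$ has packing dimension at most $\varepsilon$, and $\varepsilon$ was arbitrary.
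\end{proof}

Theorem~\ref{thm:hecke} also has a topological consequence. It is an analogue of the results on dense dilations in~\cite{Sch}, and it holds without discarding any infinite set of $n$.

\begin{corollary}
Let $Y\subset X$ be compact and $a$-invariant with positive topological entropy, and let $O\subset X$ be nonempty and open. Then for all sufficiently large $n$, every compact $a$-invariant subset of $H_n$ whose first projection is $Y$ meets $X\times O$.
\end{corollary}
\begin{proof}
Choose an ergodic measure $\mu$ of positive entropy on $Y$. If the conclusion fails for infinitely many $n$, then lifting and averaging $\mu$ gives $a$-invariant measures $\lambda_n\in\CM(H_n)$ with first marginal $\mu$ and $\lambda_n(X\times O)=0$. Since $m_X(O)>0$, this contradicts Theorem~\ref{thm:hecke}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANL} F. Adiceam, E. Nesharim and F. Lunnon, \emph{On the $t$-adic Littlewood conjecture}, Duke Math. J. 170 (2021).

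\bibitem{AGC} M. Aka and S. Gonen Cohen, \emph{Equidistribution of Hecke neighbours and continued fraction patterns}, arXiv:2611.15558.

\bibitem{BBEK} D. Badziahin, Y. Bugeaud, M. Einsiedler and D. Kleinbock, \emph{On the complexity of a putative counterexample to the $p$-adic Littlewood conjecture}, Compos. Math. 151 (2015).

\bibitem{BV} D. Badziahin and S. Velani, \emph{Multiplicatively badly approximable numbers and generalised Cantor sets}, Adv. Math. 228 (2011).

\bibitem{Belyi} G. V. Belyi, \emph{On Galois extensions of a maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem{dMT} B. de Mathan and O. Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. 143 (2004).

\bibitem{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. 21 (2011).

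\bibitem{EK} M. Einsiedler and D. Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. 143 (2007).

\bibitem{HH} S. Harrap and A. Haynes, \emph{The mixed Littlewood conjecture for pseudo-absolute values}, Math. Ann. 357 (2013).

\bibitem{KS} B. Kra and S. Schmieding, \emph{Invariant random compacts}, arXiv:2605.03993.

\bibitem{LS} L. Lai and J. Sprang, \emph{On the $P(t)$-adic Littlewood conjecture in odd characteristics}, arXiv:2606.00633.

\bibitem{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem{MT} G. A. Margulis and G. M. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994).

\bibitem{Ratner} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. 118 (1983).

\bibitem{Sch} S. Schmieding, \emph{Invariant random compacts for $\times p,\times q$ on the circle}, arXiv:2611.16008.

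\bibitem{vdPS} A. J. van der Poorten and J. Shallit, \emph{Folded continued fractions}, J. Number Theory 40 (1992).

\end{thebibliography}
\end{document}
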